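\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={15cm,24cm},centering]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Wext}{\widetilde{W}}
\newcommand{\What}{\widehat{W}}
\newcommand{\WJaff}{W_J^{\mathrm{aff}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\la}{\lambda}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\dist}{dist}
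\DeclareMathOperator{\codim}{codim}

\title{Closed $J$-folded alcove paths and the dimension of\\ basic affine Deligne--Lusztig varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a dimension formula for every nonempty basic affine Deligne--Lusztig variety in the affine flag variety, including those indexed by alcoves in the critical strips. The proof combines $J$-folded alcove paths with a new specialisation property of Newton strata. For split groups we evaluate the formula in closed form at every alcove that is far from the critical strips not containing it.
\end{abstract}

\tableofcontents

\section{Introduction}

Affine Deligne--Lusztig varieties were introduced by Rapoport~\cite{Rap} to study the reduction of Shimura varieties. The variety $X_x(b)$ depends on an element $x$ of an extended affine Weyl group and on a $\sigma$-conjugacy class~$b$. When $b$ is basic it models the intersection of a Kottwitz--Rapoport stratum with the basic locus. For basic $b$, nonemptiness was determined by G\"ortz, He and Nie~\cite{GHN}. A dimension formula for $x$ in the \emph{shrunken} Weyl chambers was conjectured by Reuman~\cite{Reu} and by G\"ortz, Haines, Kottwitz and Reuman~\cite{GHKR}, and was proved by He~\cite{He14}.

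The complement of the shrunken chambers is the union of the \emph{critical strips}, and there the dimension problem has remained open. He notes in~\cite[\S1.3]{He21} that not even a conjectural formula was available. Since then, formulae have been found for elements of Coxeter type~\cite{HNY,SSY}, and Lim~\cite{Lim} has studied alcoves in a single strip and discussed a conjectural dimension formula. More generally, Viehmann~\cite{Vie21} proved that for each $x$ there is a least class $b_{\min}$ with $X_x(b_{\min})\neq\emptyset$, and computed this dimension under a regularity hypothesis.

In this paper we compute $\dim X_x(b_{\min})$ for every $x$, and hence the dimension of every nonempty basic variety. Our main tool is the model of \emph{$J$-folded alcove paths} of Guilhot, Little and Parkinson~\cite{GLP}. Such a path is confined to the fundamental $J$-alcove, and its \emph{bounces} on the boundary are treated differently from its \emph{folds}. In~\cite{GLP} the bounces are evaluated in a character of the $J$-affine Hecke algebra. We keep them as a word in that algebra, and show that an extremal closed path has no bounces at all.

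In this introduction we take the group to be split and simple. Let $\Phi$ be its root system in a Euclidean space $V$, let $A_0$ be the fundamental alcove, and let $\bar x$ be the linear part of $x$. Choose a minimal gallery from $A_0$ to $xA_0$, and let $\gamma_k\in\Phi$ be normal to the $k$th wall crossed, pointing in the direction of travel. A \emph{loop} is a subsequence $\beta_1,\ldots,\beta_f$ of $\gamma_1,\ldots,\gamma_{\ell(x)}$, together with a vector $\eta_0\in V$, such that the vectors $\eta_j=s_{\beta_j}\eta_{j-1}$ satisfy
\begin{equation}\label{eq:loop}
\ip{\beta_j}{\eta_{j-1}}<0\quad\text{for $1\leq j\leq f$},\qquad\text{and}\qquad \eta_f=\bar x\eta_0 .
\end{equation}
Writing $\ell_R$ for reflection length in the finite Weyl group, put
$$
d(x)=\max_{\text{loops}}\big(f+\ell_R(s_{\beta_1}\cdots s_{\beta_f}\bar x)\big).
$$
Our results are the following.
\begin{itemize}
\item If $b$ is basic and $X_x(b)\neq\emptyset$ then
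$$
\dim X_x(b)=\tfrac12\big(\ell(x)+d(x)-\df(b)\big).
$$
More generally, $\dim X_x(b)\leq\frac12(\ell(x)+d(x)-\df(b))-\ip{\rho}{\nu_b}$ for all $x$ and $b$, with equality at $b=b_{\min}$ (Theorem~\ref{thm:main}).

\item Let $k_x(\alpha)$ be the signed number of walls with normal $\alpha$ between $A_0$ and $xA_0$, so that $k_x(\alpha)=0$ in the critical strip of $\alpha$. Suppose that each $|k_x(\alpha)|$ is either $0$ or greater than $|\Phi^+|$, that $\ell(x)>0$, and that the basic variety is nonempty. Then
$$
d(x)=m(x)-e(x).
$$
Here $m(x)$ counts the changes of sign of $k_x$ from $+$ to $-$ along the $\bar x$-orbits of roots, and $e(x)$ is the minimal length of $\bar x$ on the subsystem formed by the orbits on which $k_x$ vanishes (Theorem~\ref{thm:deep}). In a shrunken chamber $e(x)=0$, and $m(x)$ is the length occurring in Reuman's formula.
\end{itemize}

Two procedures were already known that compute any single $\dim X_x(b)$: the reduction method of He~\cite{He14}, and the folding algorithm of~\cite{GHKR}, developed further in~\cite{MST,MNST}. Both enter our proof. The first is a recursion in the affine Weyl group, and the second searches for folded galleries whose two ends differ by a prescribed representative of~$b$. The number $d(x)$ involves neither $b$ nor any condition on translation parts, and this is what allows it to be evaluated inside the finite Weyl group. The step that removes these conditions is geometric. We show that no irreducible component of a nonminimal Newton stratum in an Iwahori double coset is closed (Proposition~\ref{prop:axis}), and then apply purity in the manner of Mili\'cevi\'c and Viehmann~\cite{MV}.

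The paper is organised as follows. Section~\ref{sec:back} collects the results that we quote. In Section~\ref{sec:paths} we study closed $J$-folded alcove paths, and identify $d(x)$ with the maximum over all $b$ of a normalised dimension. In Section~\ref{sec:newton} we prove that this maximum is attained at $b_{\min}$. Section~\ref{sec:deep} contains the closed formula and examples.

Sections~\ref{sec:back}--\ref{sec:newton} apply to all unramified adjoint groups, split or not, and to every $x$. For arbitrary $x$ our answer is a maximum over subsequences. We eliminate the maximum only under the hypotheses of Theorem~\ref{thm:deep}.

\section{Background}\label{sec:back}

\subsection{Affine Weyl groups}

Let $G$ be an unramified adjoint group over $\mathbb{F}_q((t))$, let $L=\overline{\mathbb{F}}_q((t))$, and let $\sigma$ be the Frobenius. Let $\Phi\subseteq V$ be the root system, with simple roots $\alpha_i$ ($i\in I$), fundamental coweights $\omega_i$, coweight lattice $P$ and Weyl group $W_0$. Put $N=|\Phi^+|$, and let $\rho$ be half the sum of the positive roots. The Frobenius acts on $V$ by a diagram automorphism $\delta$, which we take to be an isometry. For $\eta\in V$ let $\eta^+$ be the dominant element of $W_0\eta$. For $y\in W_0\delta$ put
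$$
\df(y)=\dim V^{\delta}-\dim V^{y},
$$
where $V^y$ is the fixed space. If $\delta=1$ this is the reflection length. Multiplying $y$ by a reflection changes $\df(y)$ by $\pm1$.

Let $\Wext=P\rtimes W_0$ and $\What=\Wext\rtimes\langle\delta\rangle$. These groups permute the walls $H_{\alpha,k}=\{v\mid\ip{\alpha}{v}=k\}$, and $\ell(x)$ is the number of walls separating $A_0$ from $xA_0$. We absorb $\delta$ into $x$, and work with elements $x\in\Wext\delta$. We write $\bar x\in W_0\delta$ for the linear part, and $\nu_x$ for the projection of $x(0)$ onto $V^{\bar x}$. The element $x$ is \emph{straight} if $\ell(x^k)=k\ell(x)$ for all $k\geq1$.

An element is \emph{standard} if it has minimal length in its conjugacy class under the affine Weyl group and is of the form $uy$, where $y$ is straight, $y$ normalises a set $K$ of simple reflections with $W_K$ finite, $y$ is minimal in $W_Ky$, and $u\in W_K$.

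\begin{thm}[{\cite[\S2]{HN}}]\label{thm:HN}
In an affine Weyl group, possibly reducible and extended by diagram automorphisms, every element can be taken to a standard element by a sequence of conjugations by simple reflections, none of which increases the length.
\end{thm}

\subsection{Affine Deligne--Lusztig varieties}

Let $B(G)$ be the set of $\sigma$-conjugacy classes of $G(L)$. We regard these as the $G(L)$-conjugacy classes in the coset $G(L)\sigma$. A class $b$ is determined by its dominant Newton point $\nu_b$ and its Kottwitz point $\kappa(b)$. It is \emph{basic} if $\nu_b=0$. We write $b\leq b'$ if $\kappa(b)=\kappa(b')$ and $\nu_b\leq\nu_{b'}$ in the dominance order. The \emph{defect} $\df(b)$ is the rank of $G$ minus the rank of the $\sigma$-centraliser of $b$, both taken over $\mathbb{F}_q((t))$.

Each $x\in\Wext\delta$ has a lift $\dot x\in G(L)\sigma$, whose class $[x]$ has Newton point $\nu_x^+$. Let $\cI$ be the Iwahori subgroup fixing $A_0$. For $g\in b$ put $X_x(b)=\{h\cI\mid h^{-1}gh\in\cI\dot x\cI\}$, and let $B(G)_x$ be the finite set of classes for which this is nonempty. With $\dim\emptyset=-\infty$, define
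$$
E(x,b)=2\dim X_x(b)-\ell(x)+\ip{2\rho}{\nu_b}\qquad\text{and}\qquad D(x,b)=E(x,b)+\df(b).
$$

\begin{thm}\label{thm:He}
Let $x\in\Wext\delta$ and let $s$ be a simple affine reflection.
\begin{enumerate}
\item If $\ell(sxs)=\ell(x)$ then $E(x,b)=E(sxs,b)$. If $\ell(sxs)=\ell(x)-2$ then $E(x,b)=\max\{E(sxs,b),1+E(sx,b)\}$.
\item If $x=uy$ is standard then $E(x,b)=\ell(u)$ for $b=[x]=[y]$, and $E(x,b)=-\infty$ otherwise.
\item The map $y\mapsto[y]$ is a bijection from the $\Wext$-conjugacy classes of straight elements of $\Wext\delta$ to $B(G)$. For straight $y$ we have $\df([y])=\df(\bar y)$.
\end{enumerate}
\end{thm}

Part (1) is the Deligne--Lusztig reduction~\cite[Corollary~2.5.3]{GH}. For (2) and (3) see~\cite[\S\S3--4]{He14}, and for the defect see~\cite{Kot} and~\cite[\S3]{Sch}.

\subsection{Newton strata}\label{sec:strata}

For a $\delta$-orbit $o\subseteq I$ let $\varpi_o$ be the sum of the fundamental weights indexed by $o$. We call $o$ a \emph{break} of $b$ if $\ip{\alpha_i}{\nu_b}>0$ for $i\in o$. Fix $x$, put $\mu=x(0)$, and consider the classes with $\kappa(b)=\kappa([x])$. Set
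$$
n_o(b)=\lfloor\ip{\varpi_o}{\nu_b-\mu}\rfloor\qquad\text{and}\qquad n(b)=\sum_o n_o(b).
$$
The number $\ip{\varpi_o}{\nu_b-\mu}$ is an integer when $o$ is a break, and $\df(b)$ is twice the sum over all $o$ of the fractional parts of these numbers (see~\cite{Kot} and~\cite[Proposition~3.8]{Ham}). As usual for dominant vectors, $b\leq b'$ if and only if $\ip{\varpi_o}{\nu_b}\leq\ip{\varpi_o}{\nu_{b'}}$ at every break of $b$. Hence $b\leq b'$ if and only if $n_o(b)\leq n_o(b')$ for all~$o$.

For a sufficiently small congruence subgroup $\cI_m$ of $\cI$, the sets $b\cap\cI\dot x\cI$ descend to locally closed subsets $Y_b$ of the irreducible variety $Y=\cI\dot x\cI/\cI_m$, and classes can only decrease under specialisation. Moreover $\dim X_x(b)=\ell(x)-\ip{2\rho}{\nu_b}-\codim Y_b$. See~\cite[Theorem~2.23]{He16} and~\cite[\S3.1]{MV}. Therefore
\begin{equation}\label{eq:codim}
D(x,b)=\ell(x)-\ip{2\rho}{\mu}-2\codim Y_b-2n(b)\qquad\text{for $b\in B(G)_x$}.
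\end{equation}

\begin{thm}[Purity]\label{thm:purity}
Let $Z\subseteq Y$ be closed and irreducible with generic class $b$, and let $o$ be a break of $b$. The subset of $Z$ on which $\ip{\varpi_o}{\nu}<\ip{\varpi_o}{\nu_b}$ is empty or of pure codimension~$1$.
\end{thm}

For split groups this follows from~\cite[Theorem~1]{Vie13}. The general case reduces to $\mathrm{GL}_n$ by means of a representation of highest weight $c\varpi_o$ for a suitable integer $c>0$. Indeed the largest slope in this representation is $c\ip{\varpi_o}{\nu}$, and it has multiplicity one when $o$ is a break.

\section{Closed $J$-folded alcove paths}\label{sec:paths}

In this section we prove that $d(x)=\max_bD(x,b)$. Throughout, $J\subseteq I$ is $\delta$-stable.

\subsection{The $J$-affine Hecke algebra}

Let $\Phi_J$ and $W_J$ be the corresponding root subsystem and parabolic subgroup, let $V_J$ be the span of $\Phi_J$, and let $V^J=V_J^{\perp}$. The \emph{$J$-walls} are the $H_{\alpha,k}$ with $\alpha\in\Phi_J$. They cut $V$ into \emph{$J$-alcoves}, and the reflections in them generate an affine Weyl group $\WJaff$. Its simple reflections are those in the walls of
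$$
\cA_J=\{v\in V\mid 0\leq\ip{\alpha}{v}\leq1\text{ for all }\alpha\in\Phi_J^+\}
$$
(see~\cite[\S3]{GLP}). Put $\Wext_J=P\rtimes W_J$ and $\What_J=\Wext_J\rtimes\langle\delta\rangle$. Then $\What_J=\WJaff\rtimes\Omega_J$, where $\Omega_J$ is the stabiliser of $\cA_J$. Let $\ell_J$ be the length function of this group. The terms \emph{$J$-straight} and \emph{$J$-standard} refer to $\ell_J$.

Let $\cH_J$ be the Hecke algebra of $\What_J$ over $\ZZ[\xi]$, with $T_s^2=1+\xi T_s$. An element is \emph{positive} if it is an $\NN[\xi]$-linear combination of the $T_w$. By a \emph{tropical trace} we mean a function $E$, with values in $\NN\cup\{-\infty\}$, on the positive elements supported on $\Wext_J\delta$, such that
$$
E(h+h')=\max\{E(h),E(h')\},\qquad E(\xi h)=E(h)+1,\qquad E(T_sh)=E(hT_s)
$$
for all simple reflections $s$ of $\WJaff$.

\begin{lemma}\label{lem:reduce}
Let $h=T_{s_1}\cdots T_{s_r}T_{\tau}$, where the $s_i$ are simple reflections of $\WJaff$ and $\tau\in\Omega_J\cap\Wext_J\delta$. There is a finite list of pairs $(k,w)$, with $k\in\NN$ and $w\in\WJaff\tau$ $J$-standard, such that for every tropical trace $E$ we have $E(h)=\max_{(k,w)}(k+E(T_w))$. Moreover:
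\begin{enumerate}
\item the list contains a pair $(0,w)$ with $w$ conjugate to $s_1\cdots s_r\tau$ under $\WJaff$;
\item if $r>0$ and $(k,\tau)$ is in the list, then there is a simple reflection $s$ such that $E(h)\geq k+1+E(T_{s\tau})$ for every $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Braid moves and cyclic rotations of the word do not change $E(h)$. By Theorem~\ref{thm:HN} they take $h$ either to $T_w$ with $w$ $J$-standard of length $r$, or to a word $T_s^2h'=h'+\xi T_sh'$. In the second case we continue with the two shorter words $h'$ and $T_sh'$. Always choosing $h'$ gives~(1). If $r>0$, the word $T_\tau$ can only arise as $h'$, and then the accompanying term $\xi T_sh'$ gives~(2).
\end{proof}

\subsection{Orientations}

An \emph{orientation} assigns a positive side to each $J$-wall, in such a way that for every finite set of $J$-walls some $J$-alcove lies on the negative side of all of them. It defines a right $\cH_J$-module with basis $\{\bm_v\mid v\in\What_J\}$, in which $\bm_vT_\tau=\bm_{v\tau}$ for $\tau\in\Omega_J$ and
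$$
\bm_vT_s=\begin{cases}\bm_{vs}&\text{if $v\to vs$ is a positive crossing,}\\ \bm_{vs}+\xi\bm_v&\text{if $v\to vs$ is a negative crossing.}\end{cases}
$$
Indeed, on any finite set of basis elements these formulae are those of a translate of the regular representation. Let $[h]_{v,v'}$ be the coefficient of $\bm_{v'}$ in $\bm_vh$. For a word $h$ this is the sum of $\xi^{\#\text{folds}}$ over the positively folded paths of type $h$ from $v$ to $v'$, as in~\cite{Ram}. Lusztig's bound on structure constants~\cite[\S7]{Lus} gives
\begin{equation}\label{eq:bound}
\deg[T_w]_{v,v'}\leq N\qquad\text{for all $w,v,v'\in\What_J$}.
\end{equation}

If $z\in\Wext_J\delta$ preserves the orientation, then
$$
E^J_z(h)=\max_{v\in\Wext_J}\deg[h]_{v,zv}
$$
is a tropical trace, because the first step of a path can be translated by $z$ and attached at its end. Every $J$-straight $z$ preserves an orientation. Indeed the $J$-alcoves $z^{-k}\cA_J$ lie on a minimal gallery, so they eventually stay on one side of each $J$-wall, and we declare that side to be negative.

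\begin{lemma}\label{lem:standard}
Suppose that $z\in\Wext_J\delta$ preserves an orientation, and let $uy$ be $J$-standard. Then $E_z^J(T_{uy})=\ell_J(u)$ if $y$ is $\Wext_J$-conjugate to $z$, and $E_z^J(T_{uy})=-\infty$ otherwise. In particular $E_z^J$ is independent of the orientation, and $z$ is conjugate to a $J$-straight element.
\end{lemma}

\begin{proof}
Let $K$ be as in the definition of a standard element, and let $\cH_K$ be the Hecke algebra of the finite group $W_K$. The automorphism $a\mapsto a^y=T_y^{-1}aT_y$ of $\cH_K$ permutes its standard basis. Each coset in $\Wext_J/W_K$ has a unique element $v$ from which all crossings of type $K$ are positive. Then $\bm_vT_g=\bm_{vg}$ for $g\in W_K$, and the same holds for $zv$. Write the component of $\bm_vT_y$ supported on $zvW_K$ as $\bm_{zv}a$, where $a\in\cH_K$ is positive.

Since $T_y^k=T_{y^k}$, the vector $\bm_vT_{y^k}$ dominates $\bm_{z^kv}\,a\,a^y\cdots a^{y^{k-1}}$ coefficientwise. A product of $k$ generators of $\cH_K$ has a coefficient of degree at least $k-N$. So if $a$ had a term $\xi^jT_g$ with $j>0$ or $g\neq1$, then~\eqref{eq:bound} would fail for large $k$. Hence $a\in\NN$. Setting $\xi=0$, we see that $a\neq0$ if and only if $vy\in zvW_K$, and that in this case $vy=zv$. Thus $a\neq0$ for some coset if and only if $y$ is conjugate to $z$.

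For $g\in W_K$, the entry $[T_uT_y]_{vg,zvg}$ is $a$ times the coefficient of $T_g$ in $(T_gT_u)^y$. This coefficient has degree at most $\ell_J(u)$, with equality when $g$ is the longest element of $W_K$. This proves the formula. The last assertions follow from Lemma~\ref{lem:reduce} and the inequality $E^J_z(T_z)\geq0$.
\end{proof}

Take $J=I$. By Theorem~\ref{thm:He} and Lemma~\ref{lem:standard}, the functions $x\mapsto E(x,[z])$ and $x\mapsto E_z^I(T_x)$ satisfy the same recursion and agree on standard elements. Therefore
\begin{equation}\label{eq:dimpaths}
E(x,[z])=E_z^I(T_x)\quad\text{and}\quad\df([z])=\df(\bar z)
\end{equation}
whenever $z$ preserves an orientation of all walls. For split groups the first equality is a form of the folding algorithm of~\cite[\S11]{GHKR}.

\subsection{The bounce word}

Fix a reduced expression $x=s_1\cdots s_\ell\pi$ with $\ell(\pi)=0$. The \emph{periodic} positive side of $H_{\alpha,k}$, for $\alpha\in\Phi^+$, is the side on which $\ip{\alpha}{\cdot}>k$. Following~\cite[\S4.1]{GLP}, a \emph{positively $J$-folded alcove path} of type $x$ is a sequence $p=(v_0,\ldots,v_\ell,v_\ell\pi)$, with $v_k\in\Wext$ and $v_kA_0\subseteq\cA_J$, in which step $k$ is one of the following:
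\begin{enumerate}
\item a \emph{crossing}: $v_k=v_{k-1}s_k$;
\item a \emph{fold}: $v_k=v_{k-1}$, the alcove $v_{k-1}s_kA_0$ lies in $\cA_J$, and $v_{k-1}\to v_{k-1}s_k$ is negative for the periodic orientation;
\item a \emph{bounce}: $v_k=v_{k-1}$, and $v_{k-1}s_kA_0$ does not lie in $\cA_J$.
\end{enumerate}
Let $f(p)$ be the number of folds. At a bounce we have $v_{k-1}s_k=s'v_{k-1}$ for a simple reflection $s'$ of $\WJaff$.

\begin{defn}
The path $p$ is \emph{closed} if $v_\ell\pi=\tau v_0$ for some $\tau\in\Omega_J$. If $s_1',\ldots,s_r'$ are the reflections at its successive bounces, we put
$$
h(p)=T_{s_1'}\cdots T_{s_r'}T_\tau\in\cH_J\qquad\text{and}\qquad z(p)=s_1'\cdots s_r'\tau\in\Wext_J\delta.
$$
\end{defn}

\begin{prop}\label{prop:restrict}
If $z\in\Wext_J\delta$ is $J$-straight, then $\df([z])=\df(\bar z)$ and
$$
E(x,[z])=\max_p\big(f(p)+E_z^J(h(p))\big),
$$
where $p$ runs over the closed positively $J$-folded alcove paths of type $x$.
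\end{prop}

\begin{proof}
Choose a $z$-invariant orientation of the $J$-walls, and orient the other walls periodically. This is an orientation of all walls, as one sees by moving far in the direction $-\sum_{i\notin J}\omega_i$ inside a suitable $J$-alcove. The group $\What_J$ preserves the periodic orientation of the walls that are not $J$-walls. Hence the combined orientation is $z$-invariant, and~\eqref{eq:dimpaths} applies.

Write each term of a positively folded path uniquely as $g_kv_k$, with $g_k\in\WJaff$ and $v_kA_0\subseteq\cA_J$. A step at a wall that is not a $J$-wall leaves $g_k$ unchanged, and is a crossing or fold of $p=(v_k)$ with the same sign. A step at a $J$-wall is a bounce of $p$, and is a crossing or positive fold of $(g_k)$ of the corresponding type $s'$. If the original path runs from $g_0v_0$ to $zg_0v_0$, then $p$ is closed, and $(g_k)$ followed by the step $\tau$ is a path of type $h(p)$ from $g_0$ to $zg_0$. This proves $\leq$. Conversely, a closed path $p$ and a positively folded path of type $h(p)$ from any $g_0\in\Wext_J$ to $zg_0$ combine in the same way to give a path from $g_0v_0$ to $zg_0v_0$.
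\end{proof}

\subsection{Loops and the removal of bounces}

Let $\gamma_1,\ldots,\gamma_\ell$ be the roots attached to the gallery of our reduced expression, as in the introduction.

\begin{defn}
A \emph{loop} for $x$ is a pair $(\Sigma,\eta_0)$, with $\Sigma\subseteq\{1,\ldots,\ell\}$ and $\eta_0\in V$, such that the subsequence $\beta_1,\ldots,\beta_f$ indexed by $\Sigma$ satisfies~\eqref{eq:loop}. Its \emph{score} is $f+\df(s_{\beta_1}\cdots s_{\beta_f}\bar x)$. We write $d(x)$ for the largest score.
\end{defn}

The pair $(\emptyset,0)$ is always a loop. Let $x_\Sigma$ be obtained from the expression by deleting the letters indexed by $\Sigma$. Its linear part is $s_{\beta_1}\cdots s_{\beta_f}\bar x$, so the last condition in~\eqref{eq:loop} says that $\bar x_\Sigma$ fixes~$\eta_0$. We will use the following observation: if $w\delta\in W_0\delta$ fixes a dominant vector, then $\delta$ and $w$ both fix it.

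\begin{lemma}\label{lem:loops}
Every closed positively $J$-folded path $p$ of type $x$ gives a loop of score $f(p)+\df(\overline{z(p)})$, whose vector is $W_0$-conjugate to $\sum_{i\notin J}\omega_i$. Every loop $(\Sigma,\eta_0)$ has score at most $D(x,[x_\Sigma])$.
\end{lemma}

\begin{proof}
Consider the path of type $x$ that starts at $v\in\Wext$ and is folded exactly at $\Sigma$. It ends at $vx_\Sigma$, and its $j$th fold suppresses a step in the direction of the root $\bar vs_{\beta_1}\cdots s_{\beta_{j-1}}\beta_j$. Suppose that $\bar v\eta_0$ is dominant with stabiliser $W_J$. The inequalities in~\eqref{eq:loop} then say that all folds are positive for the periodic orientation and that none lies on a $J$-wall. If $vA_0\subseteq\cA_J$, such paths are exactly those obtained by straightening the bounces of a positively $J$-folded path $p$ starting at $v$; see~\cite[\S4.4]{GLP}. The path $p$ is closed if and only if $vx_\Sigma v^{-1}\in\Wext_J\delta$, and in this case $z(p)=vx_\Sigma v^{-1}$. The first statement follows.

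Given a loop, choose $v\in W_0$ of minimal length with $v\eta_0$ dominant, and let $W_J$ be the stabiliser of $v\eta_0$. Then $vA_0\subseteq\cA_J$. By the observation above, $J$ is $\delta$-stable and we obtain a closed path $p$. Lemma~\ref{lem:reduce}(1) provides a pair $(0,uy)$ for $h(p)$ with $uy$ conjugate to $z(p)$. The elements $uy$ and $y$ have the same Newton and Kottwitz points, so $[y]=[x_\Sigma]$. Proposition~\ref{prop:restrict} and Lemma~\ref{lem:standard} give
\[
D(x,[y])\geq f(p)+\ell_J(u)+\df(\bar y)\geq f(p)+\df(\bar u\bar y).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:elliptic}
Every $b\in B(G)$ equals $[z]$ for some $J$ and some $z\in\Omega_J\cap\Wext_J\delta$ such that $\bar z$ fixes no nonzero vector of $V_J$.
\end{lemma}

\begin{proof}
Let $b=[y]$ with $y$ straight. Choose a generic $\eta\in V^{\bar y}$, and $v\in W_0$ with $v\eta$ dominant. Let $W_J$ be the stabiliser of $v\eta$, and put $z=vyv^{-1}$. Then $J$ is $\delta$-stable, $z\in\Wext_J\delta$, and $V^{\bar z}\subseteq V^J$. Thus $z$ has a fixed point on $V/V^J$, and so acts there with finite order. The alcoves $z^kvA_0$ therefore visit a periodic sequence of $J$-alcoves. Since they lie on a minimal gallery, this sequence is constant. After conjugation by $\WJaff$ the element $z$ stabilises $\cA_J$.
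\end{proof}

\begin{thm}\label{thm:max}
We have $d(x)=\max_bD(x,b)$, so $d(x)$ is independent of the reduced expression. If $\delta=1$ and the maximum is attained at a class of defect $0$, then some loop with $\eta_0$ regular has $f=d(x)$.
\end{thm}

\begin{proof}
The inequality $\leq$ is Lemma~\ref{lem:loops}. Among the classes maximising $D(x,b)$ choose one of least defect, and write $b=[z]$ as in Lemma~\ref{lem:elliptic}. By Proposition~\ref{prop:restrict} and Lemmas~\ref{lem:reduce} and~\ref{lem:standard}, there are a closed positively $J$-folded path $p$ and a pair $(k,uy)$ in the list of $h(p)$ such that $y$ is $\Wext_J$-conjugate to $z$ and
$$
E(x,b)=f(p)+k+\ell_J(u).
$$
The element $y$ is $J$-straight and its powers have bounded $J$-length. Hence $y=\tau$, the element of $\Omega_J$ that closes $p$. Moreover $\bar\tau$ fixes no nonzero vector of $V_J$. It follows that
\begin{equation}\label{eq:noK}
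\text{$\tau$ normalises no nonempty set $K$ of simple reflections with $W_K$ finite,}
\end{equation}
since the inward normal roots of the walls in $K$ would be linearly independent and $\bar\tau$ would fix their sum. In particular $u=1$.

Suppose that $p$ has a bounce, and let $s$ be given by Lemma~\ref{lem:reduce}(2). By parity, the $J$-standard element $u'y'$ obtained from $s\tau$ by Theorem~\ref{thm:HN} has length $1$. If $u'\neq1$ then $y'=\tau$, contrary to~\eqref{eq:noK}. So $s\tau$ is conjugate to the $J$-straight element $y'$. We have $\df(\bar y')=\df(\bar\tau)-1$, because the fixed space of $\bar\tau$ in $V_J$ cannot become smaller. Proposition~\ref{prop:restrict} now gives
$$
D(x,[y'])\geq f(p)+k+1+\df(\bar\tau)-1=D(x,b).
$$
As $[y']$ has smaller defect than $b$, this is a contradiction.

Thus $p$ has no bounces, so $k=0$ and $D(x,b)=f(p)+\df(\bar\tau)\leq d(x)$ by Lemma~\ref{lem:loops}. Finally, if $\delta=1$ then $\df(b)=|J|$. So $\df(b)=0$ forces $J=\emptyset$, and then the vector of the loop is regular.
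\end{proof}

\section{Specialisation of Newton strata}\label{sec:newton}

In this section we show that $D(x,b)$ is largest at the least element of $B(G)_x$.

\subsection{Positive elements}

We say that $x$ is \emph{$\eta$-positive} if $\bar x\eta=\eta$ and $\ip{\gamma_k}{\eta}\geq0$ for all $k$. These are the $P$-alcove elements of~\cite{GHKR,GHN}. The next lemma follows from the Hodge--Newton decomposition proved there, but we include a direct argument.

\begin{lemma}\label{lem:positive}
If $x$ is $\eta$-positive then $\ip{\eta^+}{\nu_b}\geq\ip{\eta}{\nu_x}$ for every $b\in B(G)_x$.
\end{lemma}

\begin{proof}
We follow the recursion of Theorem~\ref{thm:He}. The claim is clear for standard elements. If the wall of $s$ is parallel to $\eta$, then $sx$ and $sxs$ are $\eta$-positive, with the same value of $\ip{\eta}{\nu}$ as $x$. Otherwise the pairs $(A_0,xA_0)$ and $(sA_0,xsA_0)$ are separated by the same walls parallel to $\eta$. They also have the same signed number of other separating walls, when these are oriented by $\eta$. For the first pair all signs are positive. Hence $\ell(sxs)\geq\ell(x)$, and in the case of equality $sxs$ is $\bar s\eta$-positive.
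\end{proof}

\subsection{Folding an axis}

Let $\cB$ be the Bruhat--Tits building of $G(L)$, with standard apartment $V$. Let $r:\cB\to V$ be the retraction centred at $A_0$, whose fibres are the $\cI$-orbits. Fix a $\delta$-orbit $o$, and write $\varpi=\varpi_o$. For points $a,a'$ of an apartment put
$$
\Delta(a,a')=\max_{w\in W_0}\ip{w\varpi}{a'-a}.
$$
This function on $\cB\times\cB$ is invariant under $G(L)$ and $\sigma$. It satisfies the triangle inequality, as one sees by retracting onto an apartment containing the two end points.

Let $g\in G(L)\sigma$ have Newton point $\nu$. Since $g$ is conjugate to a lift of an element of $\Wext\delta$, it stabilises an apartment $\mathbb{A}$. In suitable coordinates $\mathbb{A}$ contains an \emph{axis} $c(t)=c(0)+t\nu$ with $gc(t)=c(t+1)$. Comparing any orbit with the axis, and using the triangle inequality, we get
\begin{equation}\label{eq:mazur}
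\ip{\varpi}{\nu}\leq\tfrac1k\Delta(a,g^ka)\qquad\text{for all $a\in\cB$ and $k\geq1$}.
\end{equation}

Suppose now that $o$ is a break. For $v\in W_0\nu$ there is then a unique $v^\sharp\in W_0\varpi$ with $\ip{v^\sharp}{v}=\ip{\varpi}{\nu}$, and all other elements of $W_0\varpi$ have smaller pairing with $v$. The element $g$ fixes the points at infinity $\zeta^{\pm}$ of $\mathbb{A}$ in the directions $\pm\varpi$. Let $\cB_g$ be the union of the apartments having both of these points in their boundary. It is the extended building of the Levi subgroup $M$ fixing $\zeta^+$ and $\zeta^-$.

The next proof examines the folded line $r\circ c$, which is a Hecke path in the sense of Kapovich and Millson~\cite{KM}.

\begin{prop}\label{prop:axis}
Let $Z$ be an irreducible component of $Y_b$, and let $o$ be a break of $b$. At least one of the following holds.
\begin{enumerate}
\item The closure $\overline{Z}$ in $Y$ contains a point at which $\ip{\varpi_o}{\nu}<\ip{\varpi_o}{\nu_b}$.
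\item The element $x$ is $\eta$-positive for some $\eta\in W_0\varpi_o$ with $\ip{\eta}{\nu_x}=\ip{\varpi_o}{\nu_b}$.
\end{enumerate}
\end{prop}

\begin{proof}
Assume that (1) fails, and write $\nu=\nu_b$. Let $Z^\circ$ be the set of $g\in b\cap\cI\dot x\cI$ whose image lies in $Z$ and in no other component of $Y_b$. This set is nonempty and open in the stratum. It is stable under conjugation by the connected group $\cI$. Take $g\in Z^\circ$, with any choice of $\mathbb{A}$ and $c$.
\smallskip

\noindent\textit{Step 1. The vector $v^\sharp$ is the same for all velocities $v$ of the piecewise linear path $r\circ c$.}

Otherwise, after shifting the parameter, the incoming and outgoing velocities at $t=0$ satisfy $v_-^\sharp\neq v_+^\sharp$. Let $\mathcal{K}$ be the stabiliser of $c(0)$ in $\cI$. This group is connected, being conjugate to a product of the integral points of the torus and of subgroups of root groups. For $h\in\mathcal{K}$ we have $hg\in\cI\dot x\cI$, and $hg$ maps the segment $c[-1,0]$ to $hc[0,1]$.

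The condition that these two segments point in opposite directions at $c(0)$ is open in $h$, since it is opposition of parabolic subgroups in the reductive quotient at $c(0)$. It holds for $h=1$. When it holds, the translates of $c[-1,0]$ under the powers of $hg$ form a geodesic. Then $hg$ has Newton point $\nu$, and so lies in $b$. Thus an irreducible dense subset of $\mathcal{K}g$ containing $g$ maps into $Y_b$. Since $g\in Z^\circ$, all of $\mathcal{K}g$ maps into $\overline{Z}$.

For small $\epsilon>0$ choose $j,j'\in\cI$ carrying $c[-\epsilon,0]$ and $c[0,\epsilon]$, respectively, into $V$. Then $h=j^{-1}j'$ lies in $\mathcal{K}$, and
$$
\Delta(c(-\epsilon),hc(\epsilon))=\epsilon\max_{w\in W_0}\ip{w\varpi}{v_-+v_+}<2\epsilon\ip{\varpi}{\nu}.
$$
Hence $\Delta(c(-1),hc(1))<2\ip{\varpi}{\nu}$. But $hc(1)=(hg)^2c(-1)$, so by~\eqref{eq:mazur} the element $hg$ gives a point as in~(1). This is a contradiction.
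\smallskip

\noindent\textit{Step 2. We have $A_0\subseteq\cB_g$.}

Let $\eta$ be the common value of $v^\sharp$. Then $\ip{\eta}{rc(t)}-t\ip{\varpi}{\nu}$ is constant. There are $j_+,j_-\in\cI$ carrying a dominant and an antidominant sector of $\mathbb{A}$, respectively, into $V$. Let $w_\pm\in W_0$ be the linear parts of these maps. Since $r$ does not increase distances, $rc(t)-tw_\pm\nu$ is bounded as $t\to\pm\infty$. Hence $\eta=(w_\pm\nu)^\sharp=w_\pm\varpi$. In other words, $j_\pm\zeta^\pm$ is the point at infinity of $V$ in the direction $\pm\eta$.

By the Iwahori factorisation we can write $j_+j_-^{-1}=p_+p_-$, where $p_\pm\in\cI$ fixes the point at infinity $\pm\eta$. The element $j=p_+^{-1}j_+=p_-j_-$ of $\cI$ carries $\zeta^\pm$ to $\pm\eta$. So $A_0\subseteq j^{-1}V\subseteq\cB_g$.
\smallskip

\noindent\textit{Step 3. Statement (2) holds.}

Conjugating $g$ by $j$, we may assume that $\zeta^\pm$ are the points $\pm\eta$ at infinity of $V$. Since $gA_0\subseteq\cB_g$, a further conjugation by $\cI\cap M$ arranges that $gA_0\subseteq V$. Then $gA_0=xA_0$ and $g\in\dot x\cI$. An $\cI$-orbit contains only one point of the boundary of $V$, so $g\zeta^+=\zeta^+$ gives $\bar x\eta=\eta$. The element $g$ shifts the $\eta$-coordinate on $\cB_g$ by a constant. Evaluating this constant at $0\in A_0$ and on the axis gives $\ip{\eta}{\nu_x}=\ip{\eta}{x(0)}=\ip{\varpi}{\nu}$.

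Suppose that $x$ is not $\eta$-positive. Then some half-apartment $\{\ip{\alpha}{\cdot}\geq k\}$ with $\ip{\alpha}{\eta}>0$ contains $A_0$ but not $xA_0$. Let $\{u_a\mid a\in\overline{\mathbb{F}}_q\}$ be the corresponding affine root subgroup. It lies in $\cI\cap U$, where $U$ is the unipotent radical of the stabiliser of $\zeta^+$.

The automorphism $\phi(u)=g^{-1}ug$ contracts $U$, because $o$ is a break. Hence the product $n_a=\phi(u_a)^{-1}\phi^2(u_a)^{-1}\cdots$ converges, and $n_agn_a^{-1}=u_ag$. The elements $u_ag$ therefore form a curve in the stratum through $g$, and $u_ag\in Z^\circ$ for all but finitely many $a$. For these $a$, Step~2 gives $A_0\subseteq n_a\cB_g$. A $U$-orbit meets $\cB_g$ in only one point, so $n_a$ fixes $A_0$.

Filter $U$ by the value of $\ip{\cdot}{\eta}$ on roots, and let $\overline{U}$ be the graded piece of degree $\ip{\alpha}{\eta}$. This is an $L$-vector space on which $\phi$ acts $\sigma^{-1}$-linearly. The images in $\overline{U}$ of the fixers of $A_0$ and of $xA_0$ are lattices $\Lambda$ and $\phi^{-1}\Lambda$, and both are direct sums over the root spaces. By the choice of the half-apartment $\bar u_1\notin\phi^{-1}\Lambda$, that is, $\phi(\bar u_1)\notin\Lambda$. On the other hand
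$$
-\bar n_a=\sum_{k\geq1}a^{q^{-k}}\phi^k(\bar u_1)\in\Lambda
$$
for all but finitely many $a$. Modulo $\Lambda$ the sum is finite, so it is a nonzero polynomial in $a^{q^{-m}}$ for some $m$, and it has infinitely many zeros. This contradiction completes the proof.
\end{proof}

\subsection{The dimension formula}

The existence of $b_{\min}$ in the next proposition is due to Viehmann~\cite{Vie21}, and the criterion for it to be basic is due to G\"ortz, He and Nie~\cite{GHN}. Both are recovered by the proof of (2) and~(3).

\begin{prop}\label{prop:monotone}
Let $x\in\Wext\delta$.
\begin{enumerate}
\item The set $B(G)_x$ has a least element $b_{\min}$. It is basic if $x$ is not $\eta$-positive for any $\eta\neq0$.
\item We have $D(x,b)\leq D(x,b_{\min})$ for every $b$.
\item If equality holds for $b$, then it holds for every $b^\circ$ with $b_{\min}\leq b^\circ\leq b$.
\end{enumerate}
\end{prop}

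\begin{proof}
Suppose that $b,b''\in B(G)_x$ and that $o$ is a break of $b$ with $\ip{\varpi_o}{\nu_{b''}}<\ip{\varpi_o}{\nu_b}$. Let $Z$ be a component of $Y_b$ of largest dimension. Lemma~\ref{lem:positive} excludes the second alternative of Proposition~\ref{prop:axis}. By Theorem~\ref{thm:purity}, $\overline{Z}$ therefore contains a divisor whose generic class $b'$ satisfies $b'<b$ and $n_o(b')<n_o(b)$. We have $\codim Y_{b'}\leq\codim Y_b+1$, so~\eqref{eq:codim} gives
\begin{equation}\label{eq:step}
D(x,b')\geq D(x,b)+2\big(n(b)-n(b')-1\big)\geq D(x,b).
\end{equation}

If $b$ is minimal in $B(G)_x$ then no such pair $(b'',o)$ exists, so $b\leq b''$ for every $b''\in B(G)_x$. If this least class has a break, then the second alternative of Proposition~\ref{prop:axis} must hold. This proves~(1). If $b\neq b_{\min}$ we may take $b''=b_{\min}$, and (2) follows from~\eqref{eq:step} by induction on $n(b)$.

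For (3) let $b^\circ<b$. Choose a break $o$ of $b$ with $\ip{\varpi_o}{\nu_{b^\circ}}<\ip{\varpi_o}{\nu_b}$, and take $b''=b_{\min}$. Since $D(x,b)$ is maximal, equality holds throughout~\eqref{eq:step}. Thus the coordinates of $b'$ are those of $b$, except that $n_o(b')=n_o(b)-1$. Hence $b^\circ\leq b'$, and we conclude by induction.
\end{proof}

Combining Theorem~\ref{thm:max} with Proposition~\ref{prop:monotone} gives our main result.

\begin{thm}\label{thm:main}
For every $x\in\Wext\delta$ and every $b\in B(G)$ we have
$$
\dim X_x(b)\leq\tfrac12\big(\ell(x)+d(x)-\df(b)\big)-\ip{\rho}{\nu_b},
$$
with equality for $b=b_{\min}$. In particular, if $b$ is basic and $X_x(b)\neq\emptyset$ then
$$
\dim X_x(b)=\tfrac12\big(\ell(x)+d(x)-\df(b)\big).
$$
\end{thm}

\begin{remark}
The dimension problem for a connected reductive group reduces to the quasi-split inner form of its adjoint group~\cite[\S2]{GHN}. The answer then depends only on the Iwahori--Weyl group with its Frobenius action~\cite{He14,He16}. So Theorem~\ref{thm:main} also determines the basic dimensions for inner forms, for ramified groups, and in mixed characteristic.
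\end{remark}

\section{A closed formula in the critical strips}\label{sec:deep}

From now on $\delta=1$ and $\Phi$ is irreducible. We write $w=\bar x$.

\subsection{An upper bound}

For $\alpha\in\Phi$ let $k_x(\alpha)$ be the number of occurrences of $\alpha$ among $\gamma_1,\ldots,\gamma_\ell$ minus the number of occurrences of $-\alpha$. These are the coordinates of Shi~\cite{Shi}. A Weyl chamber $C$ is \emph{compatible} with $x$ if every $\gamma_k$ is positive on $C$. Such chambers correspond to the length positive elements of Schremmer~\cite{Sch}, and the chamber containing $xA_0$ is one of them. Let $\dist(C,C')$ be the number of root hyperplanes separating two chambers.

\begin{prop}\label{prop:upper}
If $C$ is compatible with $x$ then $d(x)\leq\dist(C,wC)$.
\end{prop}

\begin{proof}
Take a loop, and put $y=s_{\beta_1}\cdots s_{\beta_f}w$. Let $C_0$ be the chamber nearest to $C$ among those whose closure contains $\eta_0$, and let $C_j=s_{\beta_j}C_{j-1}$. Each step is a reflection in a hyperplane separating $C_{j-1}$ from $C$, so it decreases the distance to $C$. Hence
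\begin{equation}\label{eq:potential}
f\leq\dist(C,C_0)-\dist(C,C_f).
\end{equation}
Now $C_f=wy^{-1}C_0$, and $y$ fixes $\eta_0$. By the triangle inequality and the gate property,
$$
\dist(C,C_f)+\dist(C,wC)\geq\dist(C,y^{-1}C_0)=\dist(C,C_0)+\dist(C_0,y^{-1}C_0).
$$
The last term is at least $\ell_R(y)$, and the result follows.
\end{proof}

For the chamber containing $xA_0$, Proposition~\ref{prop:upper} and Theorem~\ref{thm:main} recover He's bound by the virtual dimension~\cite{He14}.

\subsection{Deep elements}

\begin{defn}
The element $x$ is \emph{deep} if $\ell(x)>0$ and, for each $\alpha\in\Phi$, either $k_x(\alpha)=0$ or $|k_x(\alpha)|>N$. Put
\begin{align*}
\Psi&=\{\alpha\in\Phi\mid k_x(w^j\alpha)=0\text{ for all $j\in\ZZ$}\},\\
m(x)&=\#\{\alpha\in\Phi\mid k_x(\alpha)>0\text{ and the first nonzero $k_x(w^j\alpha)$ with $j\geq1$ is negative}\}.
\end{align*}
Let $e(x)$ be the minimum, over the chambers $\fd$ of $\Psi$, of the number of hyperplanes of $\Psi$ separating $\fd$ from $w\fd$.
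\end{defn}

Let $x$ be deep. Take a generic segment from $A_0$ to $xA_0$, with displacement $v$, so that $|\ip{\alpha}{v}-k_x(\alpha)|<1$ for all $\alpha$. On each simple root of the chamber containing $v$, the value of $v$ is either less than $1$ or greater than $N$. Let $\la\neq0$ be the sum of the fundamental coweights of this chamber at the simple roots of the second kind. Every root has height at most $N$, and so
\begin{equation}\label{eq:face}
\text{$k_x(\alpha)$ and $\ip{\alpha}{\la}$ have the same sign, for every $\alpha\in\Phi$.}
\end{equation}
In particular $\Psi$ is a root subsystem.

By a \emph{$\la$-loop} for $w$ we mean a vector $\eta_0$ together with any sequence of roots $\beta_j$ that satisfies $\ip{\beta_j}{\la}>0$ and~\eqref{eq:loop}. Such a sequence has at most $N$ terms, by~\eqref{eq:potential}. If we divide our segment into $N$ equal parts, then for each root $\beta$ with $\ip{\beta}{\la}>0$ every part crosses a wall with normal $\beta$. Hence every $\la$-loop occurs in the gallery of the segment, and
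\begin{equation}\label{eq:stable}
\text{$d(x)$ is the largest score of a $\la$-loop for $w$.}
\end{equation}

\begin{lemma}\label{lem:regular}
Suppose that $x$ is deep and that $b_{\min}$ is basic. Then $x$ is not $\eta$-positive for any $\eta\neq0$, and some $\la$-loop with $\eta_0$ regular has $f=d(x)$.
\end{lemma}

\begin{proof}
On the group $\{z\in\Wext\mid\bar z\eta=\eta\}$ the functions $\sum_{\alpha>0}k_z(\alpha)\ip{\alpha}{\eta}$ and $\ip{\eta}{\nu_z}$ are homomorphisms. They are positive multiples of each other on translations, and hence everywhere. The roots $\gamma_k$ span $V$, by~\eqref{eq:face} and irreducibility. So if $x$ were $\eta$-positive with $\eta\neq0$, we would have $\ip{\eta}{\nu_x}>0$, contrary to Lemma~\ref{lem:positive}.

Next we show that some loop of score $d(x)$ has $f\geq1$. Consider the path without bounces in the proof of Theorem~\ref{thm:max}. If it had no folds either, then every root orthogonal to $V^w$ would have $k_x(\alpha)=0$. These roots span $(V^w)^\perp$, so $w\la=\la$ and $x$ would be $\la$-positive. This has just been excluded.

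Fix such a loop $(\Sigma,\eta_0)$, and put $x_n=t_{n\la}x=xt_{nw^{-1}\la}$ for $n\geq0$. By~\eqref{eq:face} lengths add in both products, and $x_n$ is deep with the same signs and the same linear part as $x$. Thus $d(x_n)=d(x)$ by~\eqref{eq:stable}, and the least class of $x_n$ is basic by Proposition~\ref{prop:monotone}(1). Our loop is a loop for both factorisations of $x_n$. So, by Lemma~\ref{lem:loops}, the function $D(x_n,\cdot)$ attains its maximum at the classes of $t_{n\la}x_\Sigma$ and $x_\Sigma t_{nw^{-1}\la}$.

Up to constants, the values of $\ip{\eta_0}{\nu}$ at these two elements are $n\ip{\eta_0}{\la}$ and $n\ip{\eta_f}{\la}$. Since $f\geq1$ we have $\ip{\eta_f}{\la}>\ip{\eta_0}{\la}$, so one of the two Newton points tends to infinity with $n$. As $\Phi$ is irreducible, for large $n$ the corresponding class lies above $[t_\omega]$, where $\omega$ is the minuscule or zero coweight with the same Kottwitz point. By Proposition~\ref{prop:monotone}(3) the maximum is also attained at $[t_\omega]$, which has defect $0$. Now apply the last part of Theorem~\ref{thm:max} to~$x_n$.
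\end{proof}

The following lemma is a form of the familiar fact that superbasic elements occur only in type~$\mathsf{A}$.

\begin{lemma}\label{lem:coxeter}
Let $x$ be deep. There is a chamber $\fd$ of $\Psi$ such that $w\fd=c\fd$, where $c$ is a product of $e(x)$ distinct simple reflections of $(\Psi,\fd)$. Moreover, if $c'$ is the product of these reflections in any other order, then $c'c^{-1}w$ is conjugate to $w$ under the Weyl group $W_\Psi$.
\end{lemma}

\begin{proof}
Let $\eta$ be a generic $w$-fixed vector in the span of $\Psi$, and let $\Psi'$ be the set of roots in $\Psi$ orthogonal to $\eta$. Then $w$ preserves $\Psi'$ and fixes no nonzero vector in its span. Since $k_x$ vanishes on $\Psi'$, the element $x$ permutes the walls of the $\Psi'$-alcove containing $A_0$. The inward normal roots in any orbit sum to zero, so an orbit contains all the walls of each component that it meets.

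Let $\Psi_1$ be a component of $\Psi'$ whose $w$-orbit consists of $a$ components. By the above, $x^a$ permutes the nodes of its affine diagram transitively. Thus $\Psi_1$ has type $\mathsf{A}$, and $w^a$ acts on it as a Coxeter element. Choose a chamber of $\Psi_1$ for which this element is a product of the simple reflections, and transport it by $w,\ldots,w^{a-1}$ to the other components in the orbit. Do this for every orbit, and let $\fd$ be the chamber of $\Psi$ that has $\eta$ in its closure and induces these chambers. Then $w\fd=c\fd$, where $c$ is the product of the chosen Coxeter elements.

The element $\theta=c^{-1}w$ preserves $\fd$, and $\theta^a$ is trivial on $\Psi_1$. Hence $\dim V^\theta-\dim V^w$ equals the length of $c$. For any chamber $\fd'$ of $\Psi$, the element $w$ is a product of a conjugate of $\theta$ and as many reflections as there are hyperplanes between $\fd'$ and $w\fd'$. So the length of $c$ is minimal, and equals $e(x)$.

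Finally, any two Coxeter elements of $\Psi_1$ are conjugate by some $g$ in its Weyl group. They are then also conjugate by $\prod_{j=0}^{a-1}\theta^jg\theta^{-j}$, which commutes with $\theta$. This proves the last statement.
\end{proof}

\begin{thm}\label{thm:deep}
Let $G$ be split and simple, let $x$ be deep, and let $b$ be basic with $X_x(b)\neq\emptyset$. Then
$$
\dim X_x(b)=\tfrac12\big(\ell(x)+m(x)-e(x)-\df(b)\big).
$$
\end{thm}

\begin{proof}
Write $m=m(x)$ and $e=e(x)$. By Theorem~\ref{thm:main} we must show that $d(x)=m-e$. For small $\epsilon>0$ put
$$
\la'=\sum_{j\geq0}\epsilon^jw^{-j}\la=\la+\epsilon w^{-1}\la'.
$$
The sign of $\ip{\alpha}{\la'}$ is that of the first nonzero term of $k_x(\alpha),k_x(w\alpha),\ldots$. So the roots orthogonal to $\la'$ are exactly those of $\Psi$. The roots with $\ip{\alpha}{\la'}>0>\ip{\alpha}{w^{-1}\la'}$ are exactly the $m$ roots counted by $m(x)$, and they satisfy $\ip{\alpha}{\la}>0$. For a chamber $\fd$ of $\Psi$, let $C(\fd)$ be the Weyl chamber contained in $\fd$ that has $\la'$ in its closure. It is compatible with $x$.
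\smallskip

\noindent\textit{Upper bound.} Take a $\la$-loop as in Lemma~\ref{lem:regular}. Let $C_0$ and $\fd$ be the chambers of $\Phi$ and of $\Psi$ containing $\eta_0$, and let $C=C(\fd)$. By~\eqref{eq:potential},
$$
d(x)=f\leq\dist(wC,wC_0)-\dist(C,wC_0).
$$
Exactly $m$ hyperplanes outside $\Psi$ separate $C$ from $wC$, so the hyperplanes outside $\Psi$ contribute at most $m$ to this difference. No hyperplane of $\Psi$ separates $wC$ from $wC_0$, and at least $e$ of them separate $C$ from $wC_0$. Hence $d(x)\leq m-e$.
\smallskip

\noindent\textit{Lower bound.} Take $\fd$ and $c$ from Lemma~\ref{lem:coxeter}, and use $C=C(\fd)$ to define simple roots and lengths in $W_0$. The simple roots of $(\Psi,\fd)$ are among these simple roots. Put $u=w^{-1}c$. The chamber $uC$ lies in $\fd$ and has $w^{-1}\la'$ in its closure. Thus $u$ has length $m$, every root that is positive on $C$ and negative on $uC$ is positive on $\la$, and $u$ permutes the simple roots of $\Psi$.

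We claim that the support $K$ of $u$ consists of all the simple roots. A simple root $\alpha\notin K$ must occur in $c$. Otherwise $w=cu^{-1}$ would fix the corresponding fundamental coweight of $C$, and $x$ would be positive for it, contrary to Lemma~\ref{lem:regular}. So $\alpha\in\Psi$. Then $u\alpha$ is a simple root in which $\alpha$ has coefficient $1$, whence $u\alpha=\alpha$. Since $-\alpha$ is dominant for $W_K$, its stabiliser in $W_K$ is generated by the simple reflections orthogonal to $\alpha$. Hence $\alpha$ is orthogonal to $K$. By irreducibility, either $K$ contains every simple root or $K$ is empty. In the second case $\Psi=\Phi$, which is impossible. This proves the claim.

Choose a reduced word $u=r_1\cdots r_m$. Mark the first occurrence of each of the $e$ letters of $c$, and let $c'$ be the product of the marked letters. Starting from $u$, delete the unmarked letters one at a time, from right to left. Consider the deletion of $r_i$, and let $v$ be the product of the marked letters to its right. The deletion is left multiplication by $s_\beta$, where $\beta=r_1\cdots r_{i-1}\alpha_{r_i}$. This root is positive on $C$ and negative on $uC$, so $\ip{\beta}{\la}>0$. The letter $r_i$ does not occur in $v$, so $r_iv>v$, and therefore $\beta$ is negative on the current chamber $r_1\cdots r_ivC$.

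For any $\eta_0\in uC$ we have thus constructed a $\la$-loop for $c'u^{-1}=c'c^{-1}w$ with $m-e$ terms. (The construction is modelled on chains in the $P$-Bruhat order; see~\cite[\S2]{KLS}.) By Lemma~\ref{lem:coxeter} this element is conjugate to $w$ under $W_\Psi$, which fixes $\la$. Conjugating the loop and applying~\eqref{eq:stable} gives $d(x)\geq m-e$.
\end{proof}

\subsection{Examples}

\begin{example}[One critical strip]
Let $x$ be deep, and suppose that $k_x$ vanishes only at $\pm\alpha$. This is the situation considered by Lim~\cite{Lim}. There are two compatible chambers, $C$ and $C'=s_\alpha C$. We have $e(x)=1$ if $w\alpha=-\alpha$, and $e(x)=0$ otherwise. For basic $b$ with $X_x(b)\neq\emptyset$, Theorem~\ref{thm:deep} becomes
$$
\dim X_x(b)=\tfrac12\Big(\ell(x)+\min\{\dist(C,wC),\dist(C',wC')\}-\df(b)\Big)-e(x).
$$
In rank two this applies to all but finitely many of the nonempty basic varieties outside the shrunken chambers.
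\end{example}

\begin{example}[Two critical strips]
Let $G=\mathrm{PGL}_4$, let $\tau$ be the element of length zero with $\tau s_i\tau^{-1}=s_{i+1}$, and let $x=\tau(s_0s_2s_1s_3)^n$ with $n\geq7$. The class $b=[\tau]$ is basic of defect $3$. The element $x$ has length $4n$, and it is taken to $\tau$ by $2n$ conjugations that each reduce the length. Hence $X_x(b)$ is nonempty, of dimension at least $2n$.

We have $|k_x(e_i-e_j)|=n$ if $i-j$ is odd, and $k_x(e_i-e_j)=0$ otherwise. The permutation $w$ is a $4$-cycle interchanging $\{1,3\}$ and $\{2,4\}$. Thus $\Psi$ has type $\mathsf{A}_1\times\mathsf{A}_1$, $m(x)=4$ and $e(x)=1$, and so $\dim X_x(b)=2n$. On the other hand $\dist(C,wC)=5$ for each of the four compatible chambers. So every choice of chamber gives the virtual dimension $2n+1$, which is not attained.
\end{example}

\end{document}
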